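\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\av}{\operatorname{avg}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\begin{document}

\title[Carleson's theorem for curved partial sums]{Carleson's theorem for curved partial sums in the plane, outside a set of dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the pointwise convergence of double Fourier series and integrals summed over the dilates of a convex domain with analytic, positively curved boundary. Suppose that the domain is not a disc centered at the origin. We prove that for every $f\in L^2$, almost everywhere convergence holds for all rotations of the domain outside a set of angles of Hausdorff dimension zero. The proof combines a broad--narrow analysis, a sum-product inverse theorem and a martingale inequality.
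\end{abstract}

\maketitle

\section{Introduction}

Let $U\subset\R^2$ be a bounded open convex set containing the origin. For $f\in L^2(\TT^2)$ or $f\in L^2(\R^2)$, the partial sums over the dilates of $U$ are
\[
S^U_\lambda f(x)=\sum_{k\in\Z^2\cap\lambda U}\hat f(k)e^{ik\cdot x},\qquad
S^U_\lambda f(x)=\frac1{(2\pi)^2}\int_{\lambda U}\hat f(\xi)e^{ix\cdot\xi}\,d\xi,
\]
respectively. When $U$ is a polygon, Carleson's theorem \cite{Ca} implies that $S^U_\lambda f\to f$ almost everywhere; see Fefferman \cite{F1} and Sj\"olin \cite{Sj}. For general $U$, the Rademacher--Menshov theorem gives convergence of the series provided that
\begin{equation}\label{RM}
\sum_k|\hat f(k)|^2\log^2(2+|k|)<\infty.
\end{equation}
See Carbery--Soria \cite{CS} for integrals. Whether the logarithm can be removed when the boundary is curved is a classical question.

\begin{conjecture}[Lusin's conjecture in the plane]\label{conj}
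Let $U$ be the unit disc or, more generally, let $\partial U$ be smooth with positive curvature. Then $S^U_\lambda f\to f$ almost everywhere for every $f\in L^2$.
\end{conjecture}

This is a problem about time averages of a propagator. If $\Phi$ is the gauge of $U$, then
\[
S^U_\lambda=1_{\{\Phi<\lambda\}}(D)=\frac12+\frac1{2\pi i}\,{\rm p.v.}\!\int e^{it\lambda}e^{-it\Phi(D)}\frac{dt}t.
\]
Such averages are the subject of local smoothing. Gao, Miao and Zheng \cite{GMZ} studied them for fractional Schr\"odinger operators by the broad--narrow method of \cite{BG}. For the wave equation, OpenAI has recently announced the sharp estimate, which implies the Bochner--Riesz conjecture; see \cite{Wa}. These estimates lose a small power or a logarithm of the frequency. That is harmless for Riesz means of positive order, but Conjecture \ref{conj} allows no loss. Nor can one work in another $L^p$ space and interpolate, because the disc multiplier is unbounded for $p\ne2$ \cite{F2}.

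We remove the logarithm in \eqref{RM} entirely, at the price of a zero-dimensional set of rotations. Write $U_\vartheta$ for $U$ rotated about the origin by the angle $\vartheta$.

\begin{theorem}\label{main}
Suppose that $\partial U$ is real-analytic with positive curvature, and that $U$ is not a disc centered at the origin. Let $f\in L^2(\TT^2)$ or $f\in L^2(\R^2)$. Then there is a set $\Theta_f$ of Hausdorff dimension zero such that
\[
\lim_{\lambda\to\infty}S^{U_\vartheta}_\lambda f(x)=f(x)\quad\text{for almost every }x,\qquad\text{whenever }\vartheta\notin\Theta_f.
\]
\end{theorem}

\begin{remark}\label{rem}
The theorem covers every non-circular ellipse, and every disc whose center is displaced from the origin, however slightly. The proof also shows that, in the two-dimensional space of shapes of centered ellipses, convergence for a given $f$ fails on a set of dimension at most one. The exceptional sets may depend on $f$, so Conjecture \ref{conj} itself is not settled here.
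\end{remark}

Both statements come from a maximal inequality for general families of curves. Let $(\mathcal A,\mu)$ be a probability space and $\Omega\subset\R^2$ an open square. Let $\Phi_a:\Omega\to\R$ be a measurable family of smooth functions, with each derivative bounded uniformly in $a\in\mathcal A$. We assume that
\begin{itemize}
\item[(H1)] $\partial_1\Phi_a\gtrsim1$, and the level curves of $\Phi_a$ have curvature $\gtrsim1$ in absolute value;
\item[(H2)] for some $0<s\le1$, all $\eta>0$ and all $\xi\ne\xi'$ in $\Omega$,
\[
\mu\{a:|\Phi_a(\xi)-\Phi_a(\xi')|\le\eta|\xi-\xi'|\}\lesssim\eta^s.
\]
\end{itemize}

\begin{theorem}\label{local}
Assume {\rm(H1)} and {\rm(H2)}, and let $\Omega_0\subset\Omega$ be compact. If ${\rm supp}\,\hat f\subset\Omega_0$, then for all $y>0$,
\[
(dx\times\mu)\Big\{(x,a):\sup_{\lambda\in\R}\big|1_{\{\Phi_a<\lambda\}}(D)f(x)\big|>y\Big\}\lesssim y^{-2}\|f\|_2^2.
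\]
\end{theorem}

For example, Theorem \ref{local} applies to the symbol $\Phi_\alpha(\tau,\xi)=\tau-|\xi|^\alpha$ of the fractional Schr\"odinger operator on the line, on compact subsets of $\{\xi>1\}$. The order $\alpha$ may be distributed according to any Frostman measure of positive dimension with compact support in $(1,\infty)$.

The main point is that, on average in $a$, the part of a level curve which matters at a given $x$ is a tiny arc. Curvature alone does not give this, since arcs shorter than the square root of the resolution look straight. For them we prove an inverse theorem: a function which correlates with linear phases along many lines, with slopes in a set of positive dimension, has a large Fourier coefficient. What then remains is a sum over nested arcs. We group its scales into very long blocks, estimate each block by the one-dimensional Carleson theorem, and add the blocks without loss by a martingale argument.

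Section \ref{s2} contains the results that we quote and three estimates, including the inverse theorem. Section \ref{s3} proves Theorems \ref{main} and \ref{local}. The appendix comments on the cases left open.

\medskip
\noindent{\bf Notations.} We write $X\lesssim Y$ for $X\le CY$, where $C$ may depend on the constants in the hypotheses. We write $M$ for the Hardy--Littlewood maximal operator and $\av_Q$ for the mean over $Q$. The operator $P_q$ is the sharp Fourier projection to a set $q$, and $f_q=P_qf$. We put $w_r(x)=r^{-2}(1+|x|/r)^{-10}$. The $\delta$-covering number of a set $B$ is $|B|_\delta$, and $\mathbb B_\delta$ is the $\delta$-ball about the origin. In $L^2_xL^p_a$ the norm in $a$ is taken first.

\section{Preliminaries}\label{s2}

Besides standard additive combinatorics, we use the following two results.

\begin{theorem}[Carleson--Hunt, Hunt--Young \cite{HY}]\label{HY}
Let $1<r<\infty$ and $w\in A_r(\R)$. The operator $f\mapsto\sup_\lambda|1_{(-\infty,\lambda)}(D)f|$ is bounded on $L^r(w)$, with a norm controlled by $r$ and the $A_r$ constant of $w$.
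\end{theorem}

\begin{theorem}[Bourgain {\cite[Theorem 7]{Bo}}; see {\cite[Section 3]{BD}}]\label{SP}
For $\kappa>0$ there are $k\in\mathbb N$ and $\tau>0$ such that the following holds for large $N$. If a probability measure $\nu$ on $[1/2,1]$ gives mass at most $\sigma^\kappa$ to each interval of radius $\sigma\in[N^{-1},N^{-\tau}]$, then
\[
\Big|\int e^{i\zeta r_1\cdots r_k}\,d\nu(r_1)\cdots d\nu(r_k)\Big|\le N^{-\tau}\qquad\text{for }|\zeta|\sim N.
\]
\end{theorem}

In the rest of this section, $\nu$ is a probability measure on a bounded interval of slopes $t$, with
\begin{equation}\label{frost}
\nu([t-\eta,t+\eta])\lesssim\eta^s.
\end{equation}
Let $M_t$ be the maximal operator along the direction $(1,t)$, and let $\mathcal C_tf=\sup_\lambda|1_{\{\xi_1+t\xi_2<\lambda\}}(D)f|$. The bound for $M_t$ below is of the type proved in \cite{CDR}.

\begin{lemma}\label{mixed}
There is $p\in(2,3)$, depending only on $s$, such that
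\[
\|M_tf\|_{L^2_xL^p_t(\nu)}+\|\mathcal C_tf\|_{L^2_xL^p_t(\nu)}\lesssim\|f\|_2.
\]
\end{lemma}

\begin{proof}
For $f\ge0$ and a suitable $m\in C_c^\infty(\R)$ we have $M_tf\lesssim Mf+\sum_{l\ge1}M_t^lf$. Here
\[
M^l_tf=\sup_k|m(2^k(D_1+tD_2))\Pi_{l-k}f|,
\]
and $\Pi_j$ is the Littlewood--Paley projection to $|\xi|\sim2^j$. By Plancherel and \eqref{frost}, $\|M_t^lf\|_{L^2_xL^2_t}\lesssim2^{-ls/2}\|f\|_2$. Also $M_t^lf\lesssim2^lMf$. Interpolating and summing in $l$, we find that $M_t$ maps $L^2$ to $L^2_xL^{p_0}_t$ for some $p_0>2$. It also maps $L^{6/5}$ to $L^{6/5}_xL^{6/5}_t$. Hence it maps $L^{4/3}$ to $L^{4/3}_xL^{p_1}_t$ for some $p_1>4/3$.

Put $v_t=(M_t|f|^{3/2})^{2/3}\ge|f|$. Then $\|v_t\|_{L^2_xL^{p_2}_t}\lesssim\|f\|_2$ with $p_2=3p_1/2>2$. On each line of slope $t$, the weight $v_t^{1/2}$ is in $A_1$ with a uniform constant \cite{CR}, and so $v_t^{-1}\in A_3$. Theorem \ref{HY} gives
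\[
\int(\mathcal C_tf)^3v_t^{-1}\lesssim\int|f|^3v_t^{-1}\le\|f\|_2^2.
\]
Apply H\"older's inequality to $\mathcal C_tf=((\mathcal C_tf)^3v_t^{-1})^{1/3}v_t^{1/3}$, with $1/p=1/3+1/(3p_2)$. Finally, decrease $p$ if necessary so that $p\le p_0$.
\end{proof}

The exponent $p$ is fixed from now on. The next lemma is an elementary relative of the weighted estimates in \cite{CIW}. Its proof uses the bilinear decomposition of \cite{TVV}.

\begin{lemma}\label{sparse}
Let $\hat F$ be supported within $O(1/L)$ of a short arc of curvature $\sim1$. Suppose that $E$ has density at most $\eta$ in every square of a grid of side $L^{1/2}$. Then
\[
\int_E|F|^2\lesssim\eta^{1/2}\log L\,\|F\|_2^2.
\]
\end{lemma}

\begin{proof}
A Whitney decomposition gives $|F|^2\le\sum_\sigma\sum_{\tau,\tau'}|F_\tau F_{\tau'}|$. Here $\sigma\ge CL^{-1/2}$ is dyadic, and $\tau,\tau'$ are arcs of length $\sigma$ at distance $\sim\sigma$, or at distance $\lesssim\sigma$ for the smallest $\sigma$.

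For each pair, tile the plane by rectangles $V$ of dimensions $L^{1/2}\times L^{1/2}/\sigma$, with the long side normal to $\tau$. Then $|E\cap V|\lesssim\eta|V|$. Let $\phi_V$ be a bump adapted to $V$, with spectrum in the dual rectangle. The spectra of $\phi_VF_\tau$ and $\phi_VF_{\tau'}$ have thickness $O(\sigma L^{-1/2})$. One of them therefore meets any reflected translate of the other in area $O(\sigma/L)=O(|V|^{-1})$. By Cauchy--Schwarz and Plancherel,
\[
\int_{E\cap V}|F_\tau F_{\tau'}|\lesssim(\eta|V|)^{1/2}|V|^{-1/2}\|\phi_VF_\tau\|_2\|\phi_VF_{\tau'}\|_2.
\]
Now sum over $V$, over the pairs, and over $\sigma$.
\end{proof}

We turn to the inverse theorem. For compactly supported $f$, define
\[
W_tf(y)=\sup_\lambda\Big|\int_\R f(x,y+tx)e^{-i\lambda x}\,dx\Big|,\qquad y\in\R.
\]

\begin{proposition}\label{inverse}
For every $\gamma>0$ there is $\varepsilon>0$ such that the following holds for large $L$. If $f$ is supported in a unit disc, $\|f\|_2\le1$, $\|\nabla f\|_\infty\le L^{10}$ and $\|\hat f\|_\infty\le L^{-\gamma}$, then
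\[
\int\|W_tf\|_{L^2(\R)}^2\,d\nu(t)\le L^{-\varepsilon}.
\]
\end{proposition}

The proof borrows the use of additive structure and of a symmetry argument from the $U^3$ inverse theorem \cite{Go,GT}, in a phase space form close to \cite{GNW}. Passing from a few dilations to the ring that they generate is a familiar step in sum-product theory \cite{BKT,Bo}.

\begin{proof}
Center the disc at the origin and suppose that the conclusion fails. We write $X\la Y$ for $X\le L^{C\varepsilon}Y$, where $C$ depends only on $s$. We write $B\prec B'$ if $B$ is covered by $\la1$ translates of $B'$. Put $\delta=L^{-50}$. After rounding to a $\delta$-lattice, the Balog--Szemer\'edi--Gowers theorem, the Pl\"unnecke inequalities and Ruzsa's covering lemma \cite{TV} give the following.
\begin{itemize}
\item[(a)] Let $B$ be $\delta$-separated. Suppose that $\ga(\#B)^2$ pairs from $B$ have their difference in a set of covering number $\la\#B$. Then there is $B'\subset B$ with $\#B'\ga\#B$ such that $\Gamma=B'-B'+\mathbb B_\delta$ satisfies $|\Gamma|_\delta\la\#B$ and $\Gamma+\Gamma\prec\Gamma$.
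\item[(b)] If $\Gamma+\Gamma\prec\Gamma$, $Z\prec\Gamma$ and $|Z|_\delta\ga|\Gamma|_\delta$, then $\Gamma\prec Z-Z+\mathbb B_\delta$.
\end{itemize}

\smallskip
\noindent\emph{Step 1. Reduction to a function with linear phases in one direction.}
By the gradient bound, we can choose functions $\lambda_t(y)$ and $b_t(y)$ on a bounded interval, constant on $\delta$-intervals, such that $|\lambda_t|\le L^{20}$ and
\[
b_t(y)=\int f(x,y+tx)e^{-i\lambda_t(y)x}\,dx+O(L^{-10}),\qquad|b_t|=W_tf+O(L^{-10}).
\]
Put $\gamma_1=\gamma s/8$. Call $[n,n+1)$, $n\in\Z$, popular for $t$ if $\lambda_t$ takes values in it on a set of measure at least $L^{-\gamma_1}$. There are $O(L^{\gamma_1})$ popular intervals. The integral above is band-limited as a function of $\lambda$. By Plancherel, each popular interval therefore contributes $O(m(t)+L^{-10})$ to $\|b_t\|_2^2$, where
\[
m(t)=\sup_\lambda\int_{|\xi_1+t\xi_2-\lambda|\le1}|\hat f|^2.
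\]
As in Kaufman's projection argument \cite{Ka}, \eqref{frost} gives
\begin{equation}\label{kauf}
\int m^2\,d\nu\lesssim\iint\frac{|\hat f(\xi)|^2|\hat f(\xi')|^2}{(1+|\xi-\xi'|)^s}\,d\xi\,d\xi'\lesssim L^{-\gamma s/2}.
\end{equation}
For the last bound, split the integral at $|\xi-\xi'|=L^{\gamma/2}$. We may assume that $\gamma\le1$ and $\varepsilon<\gamma_1/2$. We can then set $b_t(y)=0$ whenever $\lambda_t(y)$ lies in a popular interval, and retain $\int\|b_t\|_2^2\,d\nu\ga1$.

Fix a real $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and define $g_t(x,y+tx)=b_t(y)e^{i\lambda_t(y)x}\chi(x)$. Then
\[
\|g_t\|_2\lesssim1,\qquad\|\hat g_t\|_\infty\lesssim L^{-\gamma_1/2},\qquad\langle f,g_t\rangle=\|b_t\|_2^2+O(L^{-10}).
\]
Hence $\|\int g_t\,d\nu\|_2\ga1$. Expanding the square and using \eqref{frost}, we find $t_0$ and a set $V$ with $\nu(V)\ga1$ such that $|\langle g_{t_0},g_t\rangle|\ga1$ and $|t-t_0|\ga1$ for $t\in V$. The function $g=g_{t_0}/\|g_{t_0}\|_2$ satisfies
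\begin{equation}\label{gprop}
\|\hat g\|_\infty\la L^{-\gamma_1/2},\qquad\|W_tg\|_2\ga1\quad(t\in V).
\end{equation}

\smallskip
\noindent\emph{Step 2. Phase space.}
For $z=(h,\omega)\in\R^2\times\R^2$, let $\mathcal U_zg(x)=e^{i\omega\cdot x}g(x+h)$ and $A(z)=\langle\mathcal U_zg,g\rangle$. Put $\Sigma_\kappa=\{|A|\ge\kappa\}$. We measure distances and volumes in the coordinates
\[
z=(u,v),\qquad u=(h_1,\delta\omega_2),\qquad v=(h_2,-\delta\omega_1).
\]
The form of $g$ gives $\|\mathcal U_zg-g\|_2\lesssim(|z|/\delta)^{1/2}$. Thus $|A|\ge\kappa/2$ within distance $c\kappa^2\delta$ of $\Sigma_\kappa$. Since $\iint|A|^2\,dh\,d\omega=(2\pi)^2$, it follows that
\begin{equation}\label{size}
|\Sigma_\kappa|_\delta\la\delta^{-2}\qquad\text{if }\kappa\ga1.
\end{equation}
We need two facts about an arbitrary probability measure $\sigma$ on $\R^4$.
\begin{itemize}
\item[(c)] If $\sigma$ is supported in $\Sigma_\kappa$, then $z-z'\in\Sigma_{\kappa^2/2}$ with $\sigma\times\sigma$ probability at least $\kappa^2/2$.
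\item[(d)] $\int|A|^2d\sigma$ is at most the norm on $L^2(\sigma)$ of the kernel $e^{i[z,z']}$, where $[z,z']=\omega'\cdot h-\omega\cdot h'$.
\end{itemize}
For (c), choose unimodular $c(z)$ with $\|\int c(z)\mathcal U_zg\,d\sigma\|_2\ge\kappa$ and expand the square. For (d), observe that $\int|A|^2d\sigma$ is at most the norm of the Gram kernel
\[
\langle\mathcal U_zg,\mathcal U_{z'}g\rangle=e^{i[z,z']}\langle\mathcal U_{z'}^*g,\mathcal U_z^*g\rangle.
\]
Multiplying a kernel pointwise by a Gram kernel of unit vectors does not increase its norm, and (d) follows.

Let $\mathcal P_t$ be the plane $\{v=tu\}$. For $t\in V$ and $r\in\R$, put
\[
G_r(y)=\int g(x+r,y+tx+tr)\overline{g(x,y+tx)}\,dx.
\]
This vanishes unless $|r|,|y|\lesssim1$. Also $\hat G_r(\zeta)$ is the value of $A$ at the point of $\mathcal P_t$ with $u=(r,-\delta\zeta)$. Substitute $y'=y+(t-t_0)x$ for $x$ in the integral. This exhibits $G_r$ as a superposition, of total mass $\la1$, of modulations of the bumps $y\mapsto(\chi\,\chi(\cdot+r))((y'-y)/(t-t_0))$, with frequencies $\la L^{20}$. Hence $\|\hat G_r\|_1\la1$, and $\hat G_r$ is negligible for $|\zeta|>1/\delta$. In particular $\|\hat G_r\|_2\la1$, so
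\begin{equation}\label{size2}
|\Sigma_\kappa\cap\mathcal P_t|_\delta\la\delta^{-1}\qquad\text{if }\kappa\ga1.
\end{equation}

On the other hand, $(W_tg)^2\le\int|G_r|\,dr$ and $\|G_r\|_1\le1$. By \eqref{gprop}, $\|G_r\|_2\gtrsim\|G_r\|_1\ga1$ for a set of $r$ of measure $\ga1$. For these $r$ we get $\|\hat G_r\|_\infty\ge\|\hat G_r\|_2^2/\|\hat G_r\|_1\ga1$. So, for some $\kappa\ga1$, the set $\Sigma_\kappa\cap\mathcal P_t$ contains a bounded set $B_t$ of $\ga\delta^{-1}$ points whose coordinates $u_1$ are $\delta$-separated. By (c), \eqref{size2} and (a), we may refine $B_t$ so that
\[
\Gamma_t=B_t-B_t+\mathbb B_\delta\quad\text{satisfies}\quad|\Gamma_t|_\delta\la\delta^{-1},\qquad\Gamma_t+\Gamma_t\prec\Gamma_t.
\]

\smallskip
\noindent\emph{Step 3. Sum-product.}
Apply (c) to a random point of $B_t$, with $t$ drawn from $\nu$ restricted to $V$. The planes $\mathcal P_t$ and $\mathcal P_{t'}$ are transverse with angle $\sim|t-t'|$. Hence, for a set of pairs $(t,t')$ of measure $\ga1$, we have $|t-t'|\ga1$ and
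\[
|Z_{t,t'}|_\delta\ga\delta^{-2},\qquad\text{where }Z_{t,t'}=(B_t-B_{t'})\cap\Sigma_{\kappa^2/2}.
\]
By \eqref{size} and Cauchy--Schwarz, there is one such pair $(t_1,t_2)$ for which $Z_{t_1,t_2}$ and $Z_{t,t'}$ meet $\ga\delta^{-2}$ common $\delta$-cubes, for a set of pairs $(t,t')$ of measure $\ga1$. Put $\Gamma=\Gamma_{t_1}+\Gamma_{t_2}$. For those pairs, (b) gives $\Gamma_t+\Gamma_{t'}\prec\Gamma$. Thus $\Gamma_t\prec\Gamma$ for all $t$ in a set $V'\ni t_1,t_2$ with $\nu(V')\ga1$.

If $t,t'\in V'$ and $|t-t'|\ga1$, then (b) gives $\Gamma\prec\Gamma_t+\Gamma_{t'}$. Let $\pi_{t,t'}$ be the projection onto $\mathcal P_t$ along $\mathcal P_{t'}$. It follows that
\begin{equation}\label{proj}
\pi_{t,t'}\Gamma\prec\Gamma_t\prec\Gamma.
\end{equation}
Using \eqref{frost}, fix $t_3\in V'$ at distance $\ga1$ from $t_1$ and $t_2$. Consider the $t\in V'$ at distance $\ga1$ from all three. On $\mathcal P_{t_1}$, the map $\pi_{t_1,t_2}\pi_{t,t_3}$ is multiplication by the cross ratio
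\[
r(t)=\frac{(t_1-t_3)(t-t_2)}{(t_1-t_2)(t-t_3)}.
\]
Hence $r\Gamma_{t_1}\prec\Gamma_{t_1}$ for $r=r(t)$. This property of $r$ is preserved by a bounded number of sums and products.

We have $1\la|r(t)|\la1$ and $|r(t)-r(t')|\ga|t-t'|$. Restrict the law of $r(t)$ to a dyadic interval carrying mass $\ga1$, normalize it, and rescale it to $[1/2,1]$. It then gives mass $\la\eta^s$ to intervals of radius $\eta$. By Theorem \ref{SP} with $\kappa$ replaced by $s/2$, the product of $k$ independent copies has Fourier transform $O(|\zeta|^{-\tau})$ for $|\zeta|\ge L^{C\varepsilon}$. Take a sum of $\lceil2/\tau\rceil$ independent such products and undo the rescaling. We obtain a random variable $r$ with density $\la1$, such that $|r|\la1$ and $r\Gamma_{t_1}\prec\Gamma_{t_1}$ always.

For each value of $r$, a proportion $\ga1$ of the pairs $z,z'\in B_{t_1}$ satisfy $r(z-z')\in\Gamma_{t_1}+\Gamma_{t_1}$. We may discard the pairs whose coordinates $u_1$ differ by less than $L^{-C\varepsilon}$, with $C$ large. By Fubini there is $d=(u,t_1u)$, with $|u|\lesssim1$ and $|u_1|\ga1$, such that $rd\in\Gamma_{t_1}+\Gamma_{t_1}$ for all $r$ in a set $E$ of Lebesgue measure $\ga1$. The set
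\[
Z=\{rd+r'\pi_{t_3,t_2}d:r,r'\in E\}
\]
lies in the plane $\Pi=\{(\alpha u,\beta u):\alpha,\beta\in\R\}$. It satisfies $|Z|_\delta\ga\delta^{-2}$, and $Z\prec\Gamma$ by \eqref{proj}. By (b), $\Gamma\prec\Pi+\mathbb B_\delta$.

\smallskip
\noindent\emph{Step 4. Contradiction.}
The bounded set $Z_{t_1,t_2}$ lies in a translate of $\Gamma$. Hence $|A|\ga1$ on a bounded set $Y$ of volume $\ga\delta^2$ contained in the $O(\delta)$-neighborhood of a translate of $\Pi$. By Fubini, $\int|A|^2d\sigma\ga1$, where $\sigma$ is the uniform measure on a square of side $\la1$ and $\ge1$ in some translate of $\Pi$. On $\Pi$ we have
\[
[z,z']=2\delta^{-1}u_1u_2(\alpha'\beta-\alpha\beta').
\]
Translating $\Pi$ changes the kernel in (d) only by unimodular functions of $z$ and of $z'$. Thus (d) and Plancherel give $1\la\delta/|u_1u_2|$, that is, $|u_2|\la\delta$.

Consequently $\omega$ stays in a disc of radius $\la1$ on $Y$. But $\iint_Y|A|^2\,dh\,d\omega\ga1$, whereas for every $\omega$, by \eqref{gprop},
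\[
\int|A(h,\omega)|^2\,dh\sim\int|\hat g(\xi)|^2|\hat g(\xi+\omega)|^2\,d\xi\la L^{-\gamma_1}.
\]
This is a contradiction if $\varepsilon$ is small enough.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{local}}\label{s3}

We first state a broad estimate and a narrow estimate. We then deduce the theorems from them, and finally prove the two estimates.

Assume (H1) and (H2). After a finite partition, $\Omega_0$ is a small square with $10\Omega_0\subset\Omega$. Letting $\xi'\to\xi$ in (H2), we see that the law of
\[
t_a(\xi)=\partial_2\Phi_a(\xi)/\partial_1\Phi_a(\xi)
\]
satisfies \eqref{frost}, uniformly in $\xi$. We usually suppress $a$ from the notation.

Fix a smooth function $h$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Let $\psi(t)=h(2t)-h(t)$, so that $1_{\{t<0\}}=h(2^{j_0}t)+\sum_{j\ge j_0}\psi(2^jt)$. Put
\[
\Delta_j^\lambda=\psi(2^j(\Phi_a(D)-\lambda)).
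\]

\medskip
\noindent{\bf Heavy and light wave packets.}
Let $\hat\phi$ be smooth, real and supported in $[-1,1]^2$, with $\sum_{n\in\Z^2}\hat\phi(\xi-n)^2=1$. At a large scale $L=2^j$, Fourier series give
\[
f=\sum_{y\in L\Z^2}\sum_{\omega\in L^{-1}\Z^2}c_{y,\omega}\phi_{y,\omega},\qquad\phi_{y,\omega}(x)=L^{-1}e^{i\omega\cdot x}\phi\Big(\frac{x-y}L\Big),\qquad\sum|c_{y,\omega}|^2\sim\|f\|_2^2.
\]
Only frequencies $\omega$ within $2/L$ of $\Omega_0$ occur, and for every $N$,
\begin{equation}\label{packet}
|\Delta_j^\lambda\phi_{y,\omega}(x)|\lesssim_NL^{-1}(1+|x-y|/L)^{-N}\,1_{\{|\Phi_a(\omega)-\lambda|\le C_*/L\}}.
\end{equation}
Fix $\gamma=s/100$. Call $(y,\omega)$ \emph{heavy} if $|c_{y,\omega}|^2>L^{-2\gamma}\sum_{\omega'}|c_{y,\omega'}|^2$, and \emph{light} otherwise. This does not depend on $a$. Let $f^j$ be the sum of the light terms.

\begin{proposition}[Broad estimate]\label{broad}
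There is $c>0$ such that
\[
\big\|\sup_\lambda|\Delta_j^\lambda f^j|\big\|_{L^2_xL^2_a}\lesssim2^{-cj}\|f\|_2.
\]
\end{proposition}

\medskip
\noindent{\bf Blocks of scales.}
Let $r_0$ be a large integer, $r_{m+1}=\lfloor1.1r_m\rfloor$, and $j_0=10r_0$. Group the indices $j$ into the blocks $[10r_m,10r_{m+1})$, and attach to each block the number $R=2^{r_m}$. We split the blocks into a bounded number of residue classes and treat one class at a time. We thus have blocks $J_1,\dots,J_K$ with
\[
R_k^{10}\le2^j<R_k^{11}\quad(j\in J_k),\qquad R_{k+1}\ge R_k^{1000}.
\]
All estimates will be independent of $K$. Let $b_k(t)=\sum_{j\in J_k}\psi(2^jt)$. This is a difference of two dilates of $h$, and it vanishes for $|t|<R_k^{-11}$.

Fix a smooth $0\le\varphi\le1$ equal to $1$ on the unit disc and supported in its double. For $\xi\in3\Omega_0$, define
\[
T_{k,\xi}=b_k(\Phi_a(D)-\Phi_a(\xi))\,\varphi(R_k^6(D-\xi)),\qquad
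\mathcal Nf(x,a)=\sup_{\xi\in2\Omega_0}\ \sup_{k_1\le k_2}\Big|\sum_{k=k_1}^{k_2}T_{k,\xi}f(x)\Big|.
\]

\begin{proposition}[Narrow estimate]\label{narrow}
For $f\in L^2(\R^2)$ and $y>0$,
\[
\big|\{x:\|\mathcal Nf(x,\cdot)\|_{L^p_a}>y\}\big|\lesssim y^{-2}\|f\|_2^2.
\]
\end{proposition}

\begin{proof}[{\bf Proof of Theorem \ref{local}}]
The term $h(2^{j_0}(\Phi_a(D)-\lambda))f$ is $O(Mf)$. Put $B_k^\lambda=b_k(\Phi_a(D)-\lambda)$. By homogeneity and Fatou's lemma, it suffices to show that $\sup_\lambda|\sum_kB_k^\lambda f|\lesssim1$ outside a set of $(x,a)$ of measure $O(\|f\|_2^2)$.

Fix $k$ and write $R=R_k$. Let $H_k(x)$ be the set of $\omega$ such that $(y,\omega)$ is heavy at some scale $j\in J_k$, for some $y$ with $|y-x|\le2^jR^\gamma$. Then $\#H_k(x)\lesssim R^{25\gamma}$.

For each square $q$ of a grid of side $R_{k+1}^{-1}$, put $N_q(x)=\|\mathcal Nf_{3q}(x,\cdot)\|_{L^p_a}$. Let $H_k'(x)$ be the set of centers of those $q$ which meet $2\Omega_0$ and have $N_q(x)>R^{-\gamma}$. Define
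\[
X_k=\{x:\#H_k'(x)>R^{3\gamma}\},\qquad Y_k(x,a)=\sup_{q:\,N_q(x)\le R^{-\gamma}}\mathcal Nf_{3q}(x,a).
\]
Since $\sum_q\|f_{3q}\|_2^2\lesssim\|f\|_2^2$ and $p>2$, Proposition \ref{narrow} gives
\begin{equation}\label{XY}
|X_k|\lesssim R^{-\gamma}\|f\|_2^2,\qquad\iint Y_k^p\le\sum_q\int_{N_q\le R^{-\gamma}}N_q^p\lesssim R^{-\gamma(p-2)}\|f\|_2^2.
\end{equation}
We discard $\bigcup_kX_k$. Say that there is a \emph{collision} at $(k,x,a)$ if two points $\zeta,\zeta'\in H_k(x)\cup H_k'(x)$ satisfy
\[
|\zeta-\zeta'|\ge R^{-8},\qquad|\Phi_a(\zeta)-\Phi_a(\zeta')|\le R^{-9}.
\]
By (H2), for each remaining $x$ this has probability $O(R^{50\gamma-s})$.

Expand $B_k^\lambda f(x)$ and $T_{k,\xi}f(x)$ in wave packets at each scale $j\in J_k$. The cutoff $\varphi(R^6(D-\xi))$ has a kernel bounded by $Cw_{R^6}$, and \eqref{packet} remains true when it is inserted. Three kinds of terms are errors. We estimate their suprema over $\lambda$ and $\xi$ in $L^2_xL^2_a$.
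\begin{itemize}
\item The light packets are controlled by Proposition \ref{broad}.
\item The heavy packets with $|y-x|>2^jR^\gamma$ are negligible by \eqref{packet}.
\item When there is a collision, we count all heavy packets as errors. By \eqref{packet}, their total is bounded by a function of $x$ alone, of $L^2$ norm $O(R^{12\gamma}\|f\|_2)$. So this error has norm $O(R^{37\gamma-s/2}\|f\|_2)$.
\end{itemize}
All errors are thus bounded by a function $\mathcal E_k(x,a)$ with $\|\mathcal E_k\|_{L^2_xL^2_a}\lesssim R_k^{-c}\|f\|_2$.

Now fix $x,a,\lambda$, and let $\mathcal L=\{\Phi_a=\lambda\}\cap2\Omega_0$. Call $k$ \emph{active} if there is no collision and some $\omega_k\in H_k(x)$ satisfies $|\Phi_a(\omega_k)-\lambda|\le C_*R_k^{-10}$. If $k$ is not active, then by \eqref{packet} both $B_k^\lambda f(x)$ and $T_{k,\xi}f(x)$, $\xi\in\mathcal L$, are $O(\mathcal E_k)$. If $k$ is active, choose $\xi_k\in\mathcal L$ within $O(R_k^{-10})$ of $\omega_k$. Since there is no collision, every frequency in $H_k(x)$ which survives in \eqref{packet} is within $R_k^{-8}$ of $\omega_k$. Therefore
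\begin{equation}\label{replace}
B_k^\lambda f(x)=T_{k,\xi}f(x)+O(\mathcal E_k)\qquad\text{if }\xi\in\mathcal L,\ |\xi-\xi_k|\le R_k^{-7}.
\end{equation}

Link two consecutive active indices $k<k'$ if $|\xi_k-\xi_{k'}|\le4R_k^{-8}$. This divides the active indices into runs. For a run from $k_1$ to $k_2$, take $\xi=\xi_{k_2}$. By \eqref{replace},
\[
\sum_{k=k_1}^{k_2}B_k^\lambda f(x)=\sum_{k=k_1}^{k_2}T_{k,\xi}f(x)+O\Big(\sum_{k=k_1}^{k_2}\mathcal E_k\Big).
\]
For the first run, the main term is at most $\mathcal Nf$. Any other run follows an active index $k$ with $|\xi-\xi_k|\ge3R_k^{-8}$. Let $q\ni\xi$ be the grid square of side $R_{k+1}^{-1}$. Its center is not in $H_k'(x)$, for it would collide with $\omega_k$. The main term depends only on $f_{3q}$, so it is at most $Y_k$. Altogether,
\[
\sup_\lambda\Big|\sum_kB_k^\lambda f\Big|\lesssim\mathcal Nf+\sum_kY_k+\sum_k\mathcal E_k.
\]
The theorem follows from Proposition \ref{narrow}, \eqref{XY} and Chebyshev's inequality.
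\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main} and Remark \ref{rem}}]
Let $\mu$ be a probability measure on the circle which gives mass $O(\eta^{s_0})$ to arcs of length $\eta$, for some $s_0>0$. Let $\Phi_\vartheta$ be the gauge of $U_\vartheta$. In polar coordinates it is $|\xi|\rho(\arg\xi-\vartheta)$, where $\rho$ is positive, periodic, analytic and nonconstant.

Near any $\xi_0\ne0$, (H1) holds in coordinates whose first axis passes through $\xi_0$. To check (H2), consider
\[
F(\vartheta)=\int_0^1e\cdot\nabla\Phi_\vartheta(\xi+r(\xi'-\xi))\,dr,\qquad|e|=1.
\]
When $\xi=\xi'=\xi_0$, this is a nontrivial linear combination of $\rho(\arg\xi_0-\vartheta)$ and $\rho'(\arg\xi_0-\vartheta)$. It therefore does not vanish identically. By analyticity and compactness, there is $N$ such that $\sum_{i\le N}|F^{(i)}|\gtrsim1$, for all $e$ and all $\xi,\xi'$ near $\xi_0$. Then $\{|F|\le\eta\}$ is covered by $O(1)$ arcs of length $O(\eta^{1/N})$. This gives (H2) with $s=s_0/N$.

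For $2^m\le\lambda<2^{m+1}$, write $S_\lambda^{U_\vartheta}f=\varphi(C2^{-m}D)f+S_\lambda^{U_\vartheta}f^{(m)}$. Here $f^{(m)}$ has spectrum in $|\xi|\sim2^m$, and $\sum_m\|f^{(m)}\|_2^2\lesssim\|f\|_2^2$. The first term is $O(Mf)$. Rescale each $f^{(m)}$, apply Theorem \ref{local} to finitely many pieces of it, and sum over $m$. We obtain
\begin{equation}\label{global}
(dx\times\mu)\big\{\sup_\lambda|S_\lambda^{U_\vartheta}f|>y\big\}\lesssim y^{-2}\|f\|_2^2
\end{equation}
on $\R^2$.

This transfers to $\TT^2$ as in \cite{KT}. Let $f$ be a trigonometric polynomial, and let $\chi$ be a band-limited Schwartz function with $\chi\ge1$ on the unit disc. For each $\vartheta$ and all small $\epsilon$, the Euclidean maximal function of $f(x)\chi(\epsilon x)$ dominates $|\chi(\epsilon x)|$ times the periodic maximal function of $f$. Multiply \eqref{global} by $\epsilon^2$ and use Fatou's lemma. General $f\in L^2(\TT^2)$ follow by first restricting $\lambda$ to a bounded range.

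By density, $S_\lambda^{U_\vartheta}f\to f$ almost everywhere for $\mu$-almost every $\vartheta$. The set $\Theta_f$ where this fails is Borel, and it is null for every such $\mu$. By Frostman's lemma it has dimension zero.

For Remark \ref{rem}, take $\Phi_A(\xi)=\langle A\xi,\xi\rangle$, with $A$ in a compact set of positive definite matrices of trace one. Then $\Phi_A(\xi)-\Phi_A(\xi')=\langle A(\xi-\xi'),\xi+\xi'\rangle$. So the set in (H2) lies in a strip of width $O(\eta)$, and (H2) holds for any Frostman measure of exponent $1+s$. The rest of the argument is unchanged.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{broad}}]
By \eqref{packet}, the packets centered at $y$ are negligible at distance greater than $L^{1+\epsilon}$ from $y$. At the cost of a factor $L^{O(\epsilon)}$, we may therefore assume that
\[
f^j=\sum_\omega c_\omega\phi_{0,\omega},\qquad\sum|c_\omega|^2\le1,\qquad|c_\omega|\le L^{-\gamma}.
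\]
By the fundamental theorem of calculus, it suffices to take the supremum over $\lambda_m=(m+u)/L$, $m\in\Z$, uniformly in $u\in[0,1]$, provided that we also allow $\psi'$ in place of $\psi$. Put $F_m=\Delta_j^{\lambda_m}f^j$, so that $\sum_m\|F_m\|_2^2\lesssim1$.

For each $a$, partition the plane into sets $E_m$ on which $|F_m|$ is maximal. Tile the plane by squares $B$ of side $L^{1/2}$. Apply Lemma \ref{sparse} to the union of those sets $E_m\cap B$ which have density at most $\eta$ in $B$. For each $B$, at most $1/\eta$ values of $m$ remain. Group the frequencies $\omega$ into squares $\theta$ of side $L^{-1/2}$, and let $g_\theta$ be the corresponding parts of $f^j$. By local orthogonality,
\begin{equation}\label{locorth}
\int\sup_m|F_m|^2\lesssim\eta^{1/2}\log L+\eta^{-1}\sum_B\sup_\lambda\sum_\theta\int|\Delta_j^\lambda g_\theta|^2\,W_B.
\end{equation}
Here $W_B$ is a rapidly decaying weight adapted to $B$, with $\sum_BW_B\lesssim1$. It suffices to show that the last sum has mean $O(L^{-c})$ in $a$, and then to take $\eta=L^{-c/2}$.

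Put $\gamma'=\gamma s/16$ and $n_\theta^2=\sum_{\omega\in\theta}|c_\omega|^2$. Split $g_\theta=g_\theta'+g_\theta''$, where $g_\theta'$ consists of the at most $L^{2\gamma'}$ terms with $|c_\omega|>L^{-\gamma'}n_\theta$. By \eqref{packet} and Cauchy--Schwarz, the functions $g_\theta'$ contribute $O(L^{2\gamma'}m(a))$ to the sum, where
\[
m(a)=\sup_\lambda\sum_{|\Phi_a(\omega)-\lambda|\le C_*/L}|c_\omega|^2.
\]
As in \eqref{kauf}, (H2) gives $\int m^2d\mu\lesssim L^{-\gamma s/2}$. This contribution is therefore acceptable.

It remains to prove that
\begin{equation}\label{flat}
\big\|\sup_\lambda|\Delta_j^\lambda g_\theta''|\big\|_{L^2_xL^2_a}\lesssim L^{-c}n_\theta.
\end{equation}
Let $t$ be the value of $t_a$ at the center of $\theta$. After a smooth cutoff to $3\theta$, the symbol of $\Delta_j^\lambda$ is a bump adapted to an $L^{-1}\times L^{-1/2}$ rectangle in a strip $|\xi_1+t\xi_2-\lambda'|\le C/L$. Choose $\chi\in C_c^\infty(\R)$ with $\hat\chi\ne0$ on $[-C,C]$, and divide the symbol by $\hat\chi(L(\xi_1+t\xi_2-\lambda'))$. The quotient has a kernel dominated by a function of $L^1$ norm $O(1)$ which is independent of $\lambda$. Hence, for each $a$,
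\[
\big\|\sup_\lambda|\Delta_j^\lambda g_\theta''|\big\|_2\lesssim n_\theta\Big\|\sup_\lambda\Big|\int F(x-r(1,t))e^{i\lambda r}\chi(r)\,dr\Big|\Big\|_{L^2_x},\qquad F(x)=n_\theta^{-1}Lg_\theta''(Lx).
\]
The function $F$ is $\phi$ times a trigonometric polynomial of degree $O(L)$. Its coefficients have $\ell^2$ norm at most $1$ and size at most $L^{-\gamma'}$. A smooth partition of unity gives $F=C\sum_{n\in\Z^2}(1+|n|)^{-10}F_n$, where $F_n$ is supported in the unit disc about $n$ and satisfies the hypotheses of Proposition \ref{inverse} with $\gamma'$. For $F_n$, the last supremum is $O(W_tF_n(x_2-tx_1))$, and it vanishes unless $|x-n|\lesssim1$. Proposition \ref{inverse} now gives \eqref{flat}.
\end{proof}

Before proving the narrow estimate, we treat a single block. Put $T_k^*g=\sup_{\xi\in3\Omega_0}|T_{k,\xi}g|$.

\begin{lemma}\label{block}
Let $I$ run over a grid of squares of side $R_k^2$. Then
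\[
\|T_k^*g\|_{L^2_xL^p_a}\lesssim\|g\|_2,\qquad\sup_a\|T_k^*g\|_4^4\lesssim\sum_I|I|\big(\av_I|g|^2\big)^2.
\]
\end{lemma}

\begin{proof}
Write $R=R_k$. Cover $3\Omega_0$ by a grid of squares $\theta$ of side $R^{-6}$. Let $g_\theta$ be a smooth frequency localization of $g$ whose symbol is $1$ on $10\theta$. Let $\ell$ be the affine Taylor polynomial of $\Phi_a$ at the center of $\theta$, and let $t$ be the value of $t_a$ there.

Since $b_k$ has variation $O(1)$, we have $|b_k(\ell(D)-\lambda)g_\theta|\lesssim\mathcal C_tg_\theta$. Moreover,
\[
b_k(\Phi_a-\lambda)-b_k(\ell-\lambda)=\frac1{2\pi}\int\hat b_k(r)e^{ir(\ell-\lambda)}\big(e^{ir(\Phi_a-\ell)}-1\big)\,dr.
\]
Here $|r\hat b_k(r)|\lesssim_N(1+|r|/R^{11})^{-N}$. The last factor, localized near $\theta$, has a kernel bounded by $C|r|R^{-12}(1+|r|R^{-12})^Cw_{R^6}$. It follows that
\[
T_k^*g\lesssim\sup_\theta w_{R^6}*(\mathcal C_tg_\theta+M_tg_\theta).
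\]
For the first estimate, bound the supremum by an $\ell^2$ sum and use Lemma \ref{mixed}. For the second, use an $\ell^4$ sum and Theorem \ref{HY}, together with
\[
\sum_\theta\|g_\theta\|_4^4\lesssim\sum_I|I|(\av_I|g|^2)^2.
\]
This follows by interpolating between Plancherel's theorem and the bound $\|g_\theta\|_\infty\lesssim\sup_I(\av_I|g|^2)^{1/2}$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{narrow}}]
We pass to a martingale model by means of random grids, as in \cite{NTV}. We then control the model by a special function, in the spirit of \cite{Bu}. By homogeneity, it suffices to treat the case where $y$ is a large constant.

\smallskip
\noindent\emph{Step 1. The model.}
Let $\mathcal D_k$ and $\mathcal J_k$ be the squares of sides $R_k^2$ and $R_k^{100}$ in a randomly translated dyadic grid in physical space. Let $\mathcal Q_k$ be the squares of side $R_k^{-1}$ in an independently translated dyadic grid in frequency space. Throughout the proof,
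\[
I\in\mathcal D_k,\quad Q\in\mathcal D_{k+1},\quad I\subset Q,\qquad q\in\mathcal Q_k,\quad c\in\mathcal Q_{k+1},\quad c\subset q,
\]
and $\xi_c$ is the center of $c$. For a function $G$ supported in $Q$, define on $Q$
\[
d_c=(\E_{\mathcal D_k}-\E_{\mathcal J_k})\big(e^{-ix\cdot\xi_c}T_{k,\xi_c}G\big),\qquad d^*=\max_c|d_c|\le(\E_{\mathcal D_k}+\E_{\mathcal J_k})T_k^*G.
\]
Here $\E$ denotes conditional expectation, and we set $d_c=0$ if $c$ misses $2\Omega_0$.

Suppose that an input $G$ is given for each pair $(Q,q)$. Let $d_k(x,\xi)$ be the value $d_c(x)$ for the squares $Q\ni x$ and $c\ni\xi$. Let $\xi^k$ be the center of the square of $\mathcal Q_k$ containing $\xi$, and $x^k$ the center of the square of $\mathcal J_k$ containing $x$. For $l\le K$, define
\begin{equation}\label{model}
S_k^l=0\quad(k>l),\qquad S_k^l=d_k+\omega_kS_{k+1}^l\quad(k\le l),\qquad\omega_k=e^{ix^k\cdot(\xi^{k+2}-\xi^{k+1})}.
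\end{equation}
We claim that, for the inputs $G=1_Qf_q$ and a suitable choice of the grids,
\begin{equation}\label{reduce}
\mathcal Nf\le2\sup_{\xi,l}|S_1^l|+\mathcal E,\qquad\|\mathcal E\|_{L^2_xL^p_a}\lesssim\|f\|_2.
\end{equation}

Write $R=R_k$. The kernel of $T_{k,\xi}$ is $O(K_0)$, where $K_0(x)=(1+|x|/R^{11})^{-10}$, and its gradient in $\xi$ is $O(R^{11}K_0)$. For $x\in Q$ and $\xi\in c$, we pass from $T_{k,\xi}f(x)$ to $e^{ix\cdot\xi_c}d_c(x)$ in five moves.
\begin{enumerate}
\item Replace $f$ by $f_q$. The error is at most $T_k^*f_{q^+\setminus q}$, where $q^+$ is the $2R^{-6}$-neighborhood of $q$. The mean of $\sum_q\|f_{q^+\setminus q}\|_2^2$ over the grids is $O(R^{-5}\|f\|_2^2)$.
\item Replace $f_q$ by $G$. The square of the error is $O(R^{22}\int_{x'\notin Q}K_0(x-x')|f_q(x')|^2dx')$. The grid $\mathcal D_{k+1}$ separates $x$ from $x'$ with probability $O(|x-x'|/R_{k+1}^2)$.
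\item Replace $\xi$ by $\xi_c$. The error is $O(R^{11}R_{k+1}^{-1}K_0*|G|)$.
\item Replace $F=e^{-ix\cdot\xi_c}T_{k,\xi_c}G$ by $\E_{\mathcal D_k}F$. As $F$ has frequencies $O(R^{-6})$, the error is $O(R^{-4}w_{R^6}*T_k^*G)$.
\item Subtract $\E_{\mathcal J_k}F$. The symbol of $T_{k,\xi_c}$ vanishes at $\xi_c$, so for $J\in\mathcal J_k$,
\[
|\av_JF|\lesssim R^{22}|J|^{-1}\int|G(x')|\big(1+{\rm dist}(x',\partial J)/R^{11}\big)^{-8}dx'.
\]
By Cauchy--Schwarz, this error has $L^2$ norm $O(R^{-20}\|G\|_2)$.
\end{enumerate}
Bound the suprema over $Q$ and $q$ by $\ell^2$ sums and use Lemma \ref{block}. On average over the grids, each error has norm $O(R_k^{-1}\|f\|_2)$ in $L^2_xL^p_a$. Finally, the factors $e^{i(x-x^i)\cdot(\xi^{i+2}-\xi^{i+1})}$ are $1+O(R_i^{-1})$. Hence $e^{ix\cdot\xi^{k+1}}$ equals $\omega_1\cdots\omega_{k-1}$ times a unimodular factor independent of $k$, up to an error $O(R_k^{-1})$. This proves \eqref{reduce} on average.

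We require one more property of the grids. Put $e^0(I,q)=\av_I|f_q|^2$ and
\[
\eta(Q,q)=\sum_{c'\in\mathcal Q_{k+1}}\Big||Q|^{-1}\|P_{c'}(1_Qf_q)\|_2^2-1_{\{c'\subset q\}}\,e^0(Q,c')\Big|.
\]
Apply Plancherel's theorem in the translation parameter of $Q$, and then average over the frequency grid. The mean of $\sum_{Q,q,c'}\|[P_{c'},1_Q]f_q\|_2^2$ is bounded by a constant times
\[
\|f\|_2^2\,|Q|^{-1}\int|\widehat{1_Q}(\zeta)|^2\min(1,R_{k+1}|\zeta|)\,d\zeta\lesssim R_{k+1}^{-1/2}\|f\|_2^2.
\]
By Cauchy--Schwarz, we can fix grids for which \eqref{reduce} holds and also
\begin{equation}\label{disc}
\sum_{k,Q,q}|Q|\,\eta(Q,q)\lesssim\|f\|_2^2.
\end{equation}

\smallskip
\noindent\emph{Step 2. Enclosing the sums in discs.}
Here the inputs are arbitrary and $a$ is fixed. To each pair $(I,q)$ we attach $z\in\mathbb C$, a radius $r\ge40|z|$, and a child $c^*$ of $q$. For all $x\in I$ and all $l$, they will satisfy
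\begin{equation}\label{cert}
|S_k^l-z|\le r\quad(\xi\in c^*),\qquad|S_k^l|\le r-|z|\quad(\xi\in q\setminus c^*).
\end{equation}
The \emph{size} of the pair is $m=(r^2+100|z|^2)^{1/2}$. Note that $r+|z|\le1.005m$ and $r-|z|\ge0.94m$.

At level $K+1$ we take $z=r=0$. Now fix $(Q,q)$, and list the children $c_1,c_2,\dots$ of $q$ so that the sizes $m_i$ of $(Q,c_i)$ decrease. Let $z_i,r_i$ be their data. By \eqref{cert}, for all $\xi\in c_1$ we have
\[
|\omega_kS_{k+1}^l-\omega^*z_1|\le r_1,
\]
where $\omega^*(x)$ is the value of $\omega_k$ on the distinguished child of $c_1$. Put $\kappa=10^{-3}$. There are two cases on $I$.
\begin{itemize}
\item If $m_2\le0.9m_1$ and $d^*\le\kappa m_1$, take $c^*=c_1$, $z=d_{c_1}+\omega^*z_1$ and $r=r_1$. The other children have $|S_k^l|\le d^*+1.005m_2\le r-|z|$, so \eqref{cert} holds. If now $40|z|>r$, replace $(z,r)$ by $(0,r+|z|)$. This does not increase the size.
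\item Otherwise, take $z=0$ and $r=1.005m_1+d^*$, with any $c^*$.
\end{itemize}
Let $\iota=1/50$ if $m_2>0.9m_1$, and $\iota=0$ otherwise. Let $\ell=200\,{\rm Re}(\overline{\omega^*z_1}\,d_{c_1})$. Then $|\ell|\le5m_1|d_{c_1}|$. Also $\av_Q\ell=0$, since $\omega^*$ is constant on the squares of $\mathcal J_k$. In both cases the new size $m=m(I,q)$ satisfies
\begin{equation}\label{step}
m\le1.005m_1+10d^*,\qquad m^2\le(1+\iota)m_1^2+\ell+100|d_{c_1}|^2+C(d^*)^21_{\{d^*>\kappa m_1\}}.
\end{equation}

\smallskip
\noindent\emph{Step 3. Inputs of small total energy.}
We claim that, for arbitrary inputs,
\begin{equation}\label{L2}
\big\|\sup_{\xi,l}|S_1^l|\big\|_{L^2_xL^p_a}^2\lesssim\sum_{k,Q,q}\|G\|_2^2.
\end{equation}
From \eqref{step} and Taylor's formula,
\[
m^p\le\sum_im_i^p+\tfrac p2m_1^{p-2}\ell+C\big(m_1^{p-2}(d^*)^2+(d^*)^p\big).
\]
Indeed, when $\iota\ne0$ the term $m_2^p$ absorbs the increase caused by $\iota$. Put $Z=\sum_i\|m_i\|_{L^p_a}^p$, $\mathbf d=\|d^*\|_{L^p_a}$ and $\boldsymbol\ell=\int m_1^{p-2}\ell\,d\mu$. Integrating in $a$ gives
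\[
\|m\|_{L^p_a}^2\le Z^{2/p}+Z^{2/p-1}\boldsymbol\ell+C\mathbf d^2,
\]
where the middle term is omitted if $Z=0$. For $\mathbf d^p\le Z$ this follows from the concavity of $t^{2/p}$. For $\mathbf d^p>Z$, every term is $O(\mathbf d^2)$. Averaging over $Q$ and using Lemma \ref{block}, we obtain
\[
\int_Q\|m\|_{L^p_a}^2\le|Q|\sum_i\|m_i\|_{L^p_a}^2+C\|G\|_2^2.
\]
Iteration gives \eqref{L2}.

\smallskip
\noindent\emph{Step 4. Inputs dominated by an energy.}
Fix $(Q,q)$. Suppose that we are given a function $e\ge0$ on $Q$, constant on each $I$, and numbers $e_c\ge0$. Writing $E=\av_Qe$, assume that
\begin{equation}\label{energy}
\av_I|G|^2\le e|_I,\qquad\sum_ce_c\le E,\qquad\|(1-P_c)G\|_2^2\le2|Q|(E-e_c)\quad\text{for all }c.
\end{equation}
Write $e_i=e_{c_i}$ and $\mathcal V=\av_Qe^2-\sum_ce_c^2$. We claim that, for a large constant $\Lambda$,
\begin{equation}\label{bellman}
\av_Q(m^2-\Lambda e)_+^2\le\sum_i\mathcal B_i+C_\Lambda\mathcal V,\qquad\text{where }\mathcal B_i=(m_i^2-\Lambda e_i)_+^2.
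\end{equation}

Let $c_0$ maximize $e_c$. Then
\begin{equation}\label{V}
\mathcal V\ge\av_Q(e-E)^2+E(E-e_{c_0}),\qquad\mathcal V\ge e_c^2\quad\text{whenever }e_c\le E/2.
\end{equation}
The symbol of $T_{k,\xi_c}$ is bounded and vanishes on $c$. Hence
\begin{equation}\label{var}
\av_Q|d_c|^2\lesssim E-e_c.
\end{equation}
We also have, for a constant $C_0$,
\begin{equation}\label{tail}
\av_Q\tilde d^{\,4}\lesssim\mathcal V,\qquad\text{where }\tilde d=(d^*-C_0\sqrt E)_+.
\end{equation}
To see this, put $G_0=\varphi(R_k^{20}(D-\xi_{c_0}))G$ and $G_1=G-G_0$. The symbol of $T_{k,\xi}$ is smooth at scale $R_k^{-11}$, so
\[
|G_0|+T_k^*G_0\lesssim w_{R_k^{20}}*|G|\lesssim\sqrt E+v,\qquad v=w_{R_k^{20}}*(1_Q|e-E|^{1/2}).
\]
By \eqref{V}, $\|v\|_4^4\lesssim|Q|\mathcal V$. Next, $\|G_1\|_2^2\lesssim|Q|(E-e_{c_0})$, and on every $I\in\mathcal D_k$ we have $\av_I|G_1|^2\lesssim E+1_Q|e-E|+\av_Iv^2$. Lemma \ref{block} therefore gives
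\[
\|T_k^*G_1\|_4^4\lesssim E\|G_1\|_2^2+|Q|\mathcal V\lesssim|Q|\mathcal V.
\]
This proves \eqref{tail}.

Put $Y=m_1^2$ and $u=E-e_1$. If $Y\le\Lambda E/4$ and $\Lambda$ is large, the first bound in \eqref{step} gives $m^2\le\Lambda E+400\tilde d^{\,2}$. Then \eqref{bellman} follows from \eqref{V} and \eqref{tail}.

Suppose that $Y>\Lambda E/4$. On the set $\{d^*>\kappa m_1\}$ we then have $d^*\le2\tilde d$ and $Y\lesssim\tilde d^{\,2}$. By \eqref{step}, $m^2-\Lambda e\le b+X$, where
\[
b=((1+\iota)Y-\Lambda E)_+,\qquad X=\ell+100|d_{c_1}|^2+C\tilde d^{\,2}1_{\{d^*>\kappa m_1\}}-\Lambda(e-E).
\]
The terms $\ell$ and $e-E$ have mean zero, and $|d_{c_1}|^4\lesssim E|d_{c_1}|^2+\tilde d^{\,4}$. Expanding $(b+X)^2$ and using \eqref{V}--\eqref{tail}, we get
\[
\av_Q(m^2-\Lambda e)_+^2\le b^2+C_1Yu+C_\Lambda\mathcal V,
\]
with $C_1$ independent of $\Lambda$. It remains to bound $b^2+C_1Yu$ by $\mathcal B_1+\mathcal B_2+C_\Lambda\mathcal V$.

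Take $\Lambda\ge20C_1$ and put $b_0=(Y-\Lambda E)_+$, so that $b^2\le b_0^2+3\iota Y^2$. If $\iota\ne0$, then $3\iota=0.06$ and $m_2^2>0.81Y$. Note also that $\mathcal B_i\ge m_i^4/2-\Lambda^2e_i^2$. There are three cases.
\begin{itemize}
\item Let $Y\ge2\Lambda E$. Then $\mathcal B_1=(b_0+\Lambda u)^2\ge b_0^2+\Lambda Yu$. If $\iota\ne0$, then $\mathcal B_2\ge0.09Y^2$.
\item Let $Y<2\Lambda E$ and $e_1\le E/2$. Then $b\le0.52Y$ and $C_1Yu\le Y^2/5$. By \eqref{V}, $\mathcal B_1\ge Y^2/2-\Lambda^2\mathcal V$.
\item Let $Y<2\Lambda E$ and $e_1>E/2$. Then $\mathcal B_1\ge b_0^2$, and $Yu\le2\Lambda\mathcal V$ by \eqref{V}. If $\iota\ne0$, then $\mathcal B_2\ge0.3Y^2-\Lambda^2\mathcal V$, because $e_2\le E/2$.
\end{itemize}
The required bound holds in each case, which proves \eqref{bellman}.

\smallskip
\noindent\emph{Step 5. Stopping times.}
We return to the inputs $G=1_Qf_q$. Put $\mathcal M(I)=\sum_qe^0(I,q)$. The mean of $\mathcal M(I)$ over $Q$ differs from $\mathcal M(Q)$ by at most $\sum_q\eta(Q,q)$. At level $K+1$ we have $\sum_I|I|\mathcal M(I)=\|f\|_2^2$. So \eqref{disc} gives
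\begin{equation}\label{pack}
\sum_{I\in\mathcal F}|I|\mathcal M(I)\lesssim\|f\|_2^2\qquad\text{for every disjoint family }\mathcal F\subset\bigcup_{k\le K+1}\mathcal D_k.
\end{equation}
Call the maximal squares with $\mathcal M>1$ \emph{bad}. Their union has measure $O(\|f\|_2^2)$. Call a square \emph{live} if it is not contained in a bad square.

For live $Q$, write $G=G^g+G^b$, where $G^b$ is the restriction of $G$ to the bad squares $I\in\mathcal D_k$. For all other $Q$, put $G^g=G^b=0$. Outside the bad squares, \eqref{model} is the sum of the models with inputs $G^g$ and $G^b$. By \eqref{pack}, $\sum\|G^b\|_2^2\lesssim\|f\|_2^2$. So \eqref{L2} takes care of the second model.

For the first, let $\widehat Q$ denote the parent of $Q$. Starting from $\beta=0$ above level $K+1$, define recursively
\begin{align*}
\beta(Q,q)&=1_{\{Q\text{ live}\}}\big(2|Q|^{-1}\|G^b\|_2^2+\eta(Q,q)\big)+\sum_c\beta(\widehat Q,c),\\
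e(I,q)&=1_{\{I\text{ live}\}}\,e^0(I,q)+\beta(Q,q).
\end{align*}
Then \eqref{energy} holds for $G^g$, with $e|_I=e(I,q)$ and $e_c=e(Q,c)$. This is trivial if $Q$ is not live. If $Q$ is live, then
\[
E=|Q|^{-1}\big(\|G\|_2^2+\|G^b\|_2^2\big)+\eta(Q,q)+\sum_c\beta(\widehat Q,c).
\]
The definition of $\eta$ now gives $E\ge\sum_ce_c$, and also
\[
|Q|(E-e_c)\ge\|(1-P_c)G\|_2^2+\|G^b\|_2^2\ge\tfrac12\|(1-P_c)G^g\|_2^2.
\]

The quantity $\beta(Q)=\sum_q\beta(Q,q)$ increases as $Q$ shrinks. By \eqref{disc} and \eqref{pack}, its maximum over $Q\ni x$ has integral $O(\|f\|_2^2)$. Iterate \eqref{bellman} downwards from level $K+1$. Stop at $Q$ if $\beta(Q)>1$, and otherwise continue to level $1$. The squares at which we stop early have total measure $O(\|f\|_2^2)$, and they do not depend on $a$. Every terminal square $I$ satisfies $\sum_qe(I,q)\le2$. The terms $\mathcal V$ telescope, so for each $a$,
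\[
\sum_{I\text{ terminal}}|I|\sum_q\big(m(I,q)^2-\Lambda e(I,q)\big)_+^2\lesssim\sum_{I\text{ terminal}}|I|\sum_qe(I,q)^2\lesssim\|f\|_2^2.
\]
The last inequality uses \eqref{pack}. By \eqref{cert}, outside a set of $x$ of measure $O(\|f\|_2^2)$, the model with inputs $G^g$ therefore satisfies $\sup_{\xi,l}|S_1^l|\lesssim1+F$, where $\iint F^4\,dx\,d\mu\lesssim\|f\|_2^2$. Since $p<4$, the proposition follows from Chebyshev's inequality and \eqref{reduce}.
\end{proof}

\section{Appendix}

\noindent{\bf On Conjecture \ref{conj}.}
Fix $a$ and replace $L^p_a$ by the absolute value. Lemma \ref{block} then follows from Theorem \ref{HY} alone, and the proof of Proposition \ref{narrow} goes through. So the narrow operator $\mathcal N$ is of weak type $(2,2)$ for each individual phase, including that of the centered disc. We use the parameter only to exclude interactions between separated arcs of one level curve. A proof of Conjecture \ref{conj} along these lines would have to estimate those interactions without loss.

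\medskip
\noindent{\bf On other families.}
The ellipses $a\xi_1^2+\xi_2^2<1$ violate (H2) along the coordinate axes, where the normal does not move with $a$. We therefore do not obtain a zero-dimensional exceptional set for this family. In higher dimensions, an analogue of Proposition \ref{inverse} needs a stronger hypothesis than non-concentration of the directions near hyperplanes. Indeed, for a quadratic form $\mathfrak q$, the function $e^{iL\mathfrak q(x)}$ has a linear phase on every line whose direction lies on the cone $\mathfrak q=0$.

\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010), 193--236.

\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017), 744--771.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

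\bibitem{BKT} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. 14 (2004), 27--57.

\bibitem{Bu} D. L. Burkholder, \emph{Boundary value problems and sharp inequalities for martingale transforms}, Ann. Probab. 12 (1984), 647--702.

\bibitem{CIW} A. Carbery, M. Iliopoulou and H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, Rev. Mat. Iberoam. 40 (2024), 1387--1418.

\bibitem{CS} A. Carbery and F. Soria, \emph{Almost-everywhere convergence of Fourier integrals for functions in Sobolev spaces, and an $L^2$-localisation principle}, Rev. Mat. Iberoam. 4 (1988), 319--337.

\bibitem{Ca} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966), 135--157.

\bibitem{CDR} M. Christ, J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal operators related to the Radon transform and the Calder\'on--Zygmund method of rotations}, Duke Math. J. 53 (1986), 189--209.

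\bibitem{CR} R. Coifman and R. Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. 79 (1980), 249--254.

\bibitem{F1} C. Fefferman, \emph{On the convergence of multiple Fourier series}, Bull. Amer. Math. Soc. 77 (1971), 744--745.

\bibitem{F2} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971), 330--336.

\bibitem{GMZ} C. Gao, C. Miao and J. Zheng, \emph{Improved local smoothing estimates for the fractional Schr\"odinger operator}, Bull. Lond. Math. Soc. 54 (2022), 54--70.

\bibitem{Go} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem for arithmetic progressions of length four}, Geom. Funct. Anal. 8 (1998), 529--551.

\bibitem{GT} B. Green and T. Tao, \emph{An inverse theorem for the Gowers $U^3(G)$ norm}, Proc. Edinb. Math. Soc. 51 (2008), 73--153.

\bibitem{GNW} D. Gross, S. Nezami and M. Walter, \emph{Schur--Weyl duality for the Clifford group with applications}, Comm. Math. Phys. 385 (2021), 1325--1393.

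\bibitem{HY} R. Hunt and W.-S. Young, \emph{A weighted norm inequality for Fourier series}, Bull. Amer. Math. Soc. 80 (1974), 274--277.

\bibitem{Ka} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika 15 (1968), 153--155.

\bibitem{KT} C. Kenig and P. Tomas, \emph{Maximal operators defined by Fourier multipliers}, Studia Math. 68 (1980), 79--83.

\bibitem{NTV} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003), 151--239.

\bibitem{Sj} P. Sj\"olin, \emph{Convergence almost everywhere of certain singular integrals and multiple Fourier series}, Ark. Mat. 9 (1971), 65--90.

\bibitem{TVV} T. Tao, A. Vargas and L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. 11 (1998), 967--1000.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

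\bibitem{Wa} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.

\end{thebibliography}

\end{document}
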